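\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{theor}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\Mbar}{\overline{\mathsf M}}
\newcommand{\N}{\mathsf N}
\newcommand{\B}{\mathsf B}
\newcommand{\Bbar}{\overline{\mathsf B}}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{\textbf{Franchetta's conjecture for arbitrary level structures}}
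\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
By the strong form of Franchetta's conjecture, the rational points of the Picard scheme of the generic curve are the powers of the canonical bundle. Over a finite \'etale cover of the moduli stack new points appear: torsion line bundles, theta characteristics and, more generally, roots of powers of the canonical bundle. Hain showed that for abelian level structures there are no others.

We prove the same statement for every finite \'etale cover of the complex moduli stack $\M_{g,n}$, that is, for every subgroup of finite index of the mapping class group. As a consequence, the Jacobian of a very general pointed curve is not an isogeny factor of the Prym variety of any cover branched only at the markings.
\end{abstract}

\section{Introduction}
Which line bundles can be chosen algebraically on all curves of a given genus at once? We answer this question when the choice is allowed to have finitely many values, provided that it does not ramify.

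We work over $\CC$ and assume $g\ge 1$ and $2g-2+n>0$. On the universal curve over $\M_{g,n}$ we write $\omega$ for the relative dualizing sheaf and $\sigma_1,\dots,\sigma_n$ for the markings.

\subsection{No level structure: $\omega$ and the markings generate}
Franchetta conjectured that the Picard group of the generic curve is generated by $\omega$. Arbarello and Cornalba \cite{AC1} deduced this from Harer's theorem \cite{Har}. The strong form concerns rational sections of the relative Picard scheme. For $g\ge3$ it is due to Mestrano \cite{Me} and Kouvidakis \cite{Ko}. Schr\"oer \cite{Sc} treats pointed curves in all characteristics: the sections are the classes of the bundles $\omega^{\otimes k}(\sum_i h_i\sigma_i)$.

\subsection{Level structures: roots appear}
By a \emph{cover} of $\M_{g,n}$ we mean a connected stack $\M'$ which is finite, \'etale and representable over it. Covers correspond to subgroups $\Gamma$ of finite index in the pure mapping class group $\Mod_{g,n}$. They include the moduli of curves with abelian or nonabelian level structure, and the components of the Hurwitz spaces of covers of genus-$g$ curves.

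When $r$ divides the degree of $\omega^{\otimes k}(\sum_i h_i\sigma_i)$, the isomorphism classes of its $r$th roots form a finite \'etale stack
\begin{equation}\label{eq:roots}
\mathsf R(r,k,h)\longrightarrow \M_{g,n}
\end{equation}
of degree $r^{2g}$. Over each of its components the Picard scheme has an obvious section. The natural extension of Franchetta's conjecture asserts that every section over every cover is pulled back from one of these. Two examples show why \'etaleness and the ground field matter.

\begin{exa}
A general curve of genus $4$ has two trigonal pencils. They define a section over a quadratic extension of the function field of $\M_4$. The pencils come together on the curves with a vanishing theta constant, so they are not roots of the same bundle.
\end{exa}

\begin{exa}
In characteristic $p\equiv 3\bmod 4$, the universal elliptic curve of level $4$ has sections of infinite order \cite{Sh2}.
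\end{exa}

For $(g,n)=(1,1)$ the extended conjecture is Shioda's theorem on elliptic modular surfaces \cite{Sh}. For $g\ge3$ the closest result is that of Hain \cite[\S12]{Ha}, who proves it for abelian level structures. Hain attaches to a section a class in $H^1(\Gamma,H_1(\Sigma,\QQ))$, where $\Sigma$ is the underlying surface, and computes this group from Johnson's description of the abelianization of the Torelli group. This method requires control of the homology of the intersection of $\Gamma$ with the Torelli group. To our knowledge, the case of an arbitrary $\Gamma$ has remained open.

\subsection{Arbitrary level structures: only roots appear}
Our result has no hypothesis on $\Gamma$ and no restriction on the genus.

\medskip
\noindent\textbf{\ref{thm:main} Theorem.}
\emph{Let $\M'$ be a cover of $\M_{g,n}$ and let $\nu$ be a rational section of the relative Picard scheme over $\M'$. There are integers $r\ge1$, $k$, $h_1,\dots,h_n$ such that
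$$r\nu=\big[\omega^{\otimes k}(h_1\sigma_1+\dots+h_n\sigma_n)\big].$$}

We draw two consequences.

\smallskip
\noindent\textbf{A characterization of the moduli of roots.}
The irreducible multisections of the universal Picard scheme which are \'etale over $\M_{g,n}$ are exactly the components of the stacks \eqref{eq:roots}; see Corollary \ref{cor:multi}.

\smallskip
\noindent\textbf{Prym varieties.}
Let $(C,x_1,\dots,x_n)$ be very general, and let $C'\to C$ be any finite cover branched only at the $x_i$. Corollary \ref{cor:prym} shows that $J(C)$ occurs exactly once among the isogeny factors of $J(C')$. Information of this kind is usually obtained from big monodromy theorems. These are available for abelian covers \cite{Lo}, and when the genus is large compared with the representations of the Galois group \cite{LLS}. Here the Galois group is arbitrary. Note that \emph{constant} factors, the subject of the conjecture of Putman and Wieland \cite{PW}, do occur in genus two \cite{Ma}.

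\subsection{The method: reduction to genus one}
We do not compute the cohomology of $\Gamma$. Instead, we extend $\M'$ to an \emph{\'etale} cover of a stack of twisted curves. A section then becomes a line bundle on a complete family, and its restriction to a boundary stratum is a section of the same kind for a smaller moduli problem.

For $\M_{1,2}$ the theorem follows from Shioda's theorem and the Manin--Mumford conjecture. We show that this single case determines the degrees of the line bundle on the components of all stable curves. After subtracting $\omega$, the markings and some vertical divisors with suitable coefficients, all these degrees vanish. An intersection-theoretic argument shows that what remains is torsion.

\subsection{Structure of the paper}
Section \ref{sect:prelim} collects what we need on twisted curves and on mapping class groups. In Section \ref{sect:degrees} we treat genus one and determine the degrees at the boundary. The theorem and its corollaries are proved in Section \ref{sect:main}.

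\section{Terminology and preliminaries}\label{sect:prelim}
We abbreviate $\M=\M_{g,n}$, $\Mbar=\Mbar_{g,n}$ and $\Mod=\Mod_{g,n}$. Picard groups are written additively, and $\Pic_\QQ$ stands for $\Pic\otimes\QQ$.

\subsection{Sections}
A \emph{section} over a cover $\M'$ is a rational section of the relative Picard scheme of the universal curve. It is defined everywhere, by Weil's extension theorem, because $\M'$ is smooth and the components of the Picard scheme are torsors under an abelian scheme. We call a section \emph{tautological} if it satisfies the conclusion of Theorem \ref{thm:main}. This can be checked after passing to a larger cover.

\begin{rem}\label{rem:gerbe}
A connected Deligne--Mumford stack $\B$ which is proper and \'etale over $\M$, but not necessarily representable, is a gerbe over a cover of $\M$. The relative Picard scheme is representable over $\M$. Hence a line bundle on the universal curve over $\B$ defines a section over that cover.
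\end{rem}

\subsection{Twisted curves}\label{sect:twisted}
For $l\ge1$, let $\M(l)$ be the stack of $n$-pointed stable twisted curves, in the sense of Abramovich and Vistoli \cite{AV}, whose stabilizers have order $l$ at the nodes and are trivial elsewhere. These are Chiodo's $l$-stable curves. We use the following description, due to Olsson \cite{Ol} and Chiodo \cite[\S4]{Ch}.

The stack $\M(l)$ is smooth, proper and of Deligne--Mumford type, and $\M(l)\to\Mbar$ is an isomorphism over $\M$. Let $U$ be a polydisc carrying the universal deformation of a stable curve. Choose coordinates which include a smoothing parameter $t_e$ for each node $e$. Over $U$, the stack $\M(l)$ is the quotient of the polydisc
\begin{equation}\label{eq:chart}
\widetilde U\to U,\qquad t_e=s_e^{\,l},
\end{equation}
by $\prod_e\mu_l$.

Let $\M'\to\M$ be a Galois cover with group $G$ such that $\M'$ is a quasi-projective scheme. Every cover is dominated by one of this kind. Put $l=\#G$, let $\N$ be the normalization of $\M(l)$ in $\M'$, and let $\Ccal\to\N$ be the pullback of the universal stable curve. We keep this notation throughout.

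\begin{lem}\label{lem:N}
\begin{enumerate}
\item[I.] The morphism $\N\to\M(l)$ is an \'etale $G$-torsor. In particular, $\N$ is smooth and proper.
\item[II.] The stack $\Ccal$ is normal, and its Weil divisors are $\QQ$-Cartier. Every section over $\M'$ has a positive multiple which is induced by a line bundle on $\Ccal$.
\item[III.] Let $\Mbar_{1,k}\to\Mbar$ be a gluing morphism in which all the other pointed curves being glued are smooth and fixed. Then each connected component $\Bbar$ of $(\Mbar_{1,k}\times_{\Mbar}\N)_{\rm red}$ is smooth. Its open substack $\B$ lying over $\M_{1,k}$ is proper and \'etale over $\M_{1,k}$.
\end{enumerate}
\end{lem}
\begin{proof}
The fundamental group of the complement of the boundary in $\widetilde U$ is generated by the loops around the divisors $s_e=0$. They map to $l$th powers of Dehn twists, hence to $1$ in $G$. So the cover is trivial there, and (I) follows.

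At a node, $\Ccal$ has the local equation $xy=s_e^l$. It is the quotient by $\mu_l$ of the smooth chart $zw=s_e$ of the twisted curve. Thus $\Ccal$ is normal, and $l$ times any Weil divisor is Cartier. The obstruction to representing a section by a divisor on the generic fibre lies in the Brauer group of $\CC(\M')$, which is torsion. Taking the closure of a divisor representing a multiple of the section gives (II).

For (III), choose the coordinates on $U$ so that $\Mbar_{1,k}$ is given by the vanishing of two sets of coordinates: the parameters $t_e$ of the gluing nodes, and the moduli of the fixed curves. Its reduced inverse image in $\widetilde U$ is the corresponding coordinate subspace. This subspace is smooth, and it maps isomorphically onto its image when the genus-one curve has no node. By (I), it is a chart of $\Bbar$. Properness follows from that of $\N$.
\end{proof}

\subsection{Surfaces}
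Fix a closed oriented surface $\Sigma$ of genus $g$ with marked points $x_1,\dots,x_n$. A \emph{multicurve} $\mu$ is a set of disjoint, pairwise nonisotopic simple closed curves in $\Sigma\setminus\{x_i\}$, none of which bounds a disc with at most one marked point.

A \emph{piece} is a connected component $S$ of the complement of a multicurve, taken up to isotopy. Its \emph{cuffs} are the curves adjacent to it; they form a multicurve $\partial S$. Its \emph{ends} are its marked points and the sides of the cuffs which face it. A \emph{pair of pants} is a piece of genus zero with three ends.

\begin{defn}
Let $P$ be a pair of pants such that $\Sigma\setminus\overline P$ is nonempty and connected. We say that $P$ has \emph{type $0$} if it has three distinct cuffs. For $1\le i\le n$, we say that it has \emph{type $i$} if it contains $x_i$ and has two distinct cuffs.
\end{defn}

The cuffs of such a pair of pants are nonseparating. Type $0$ occurs when $g\ge2$, and the other types occur when $(g,n)\ne(1,1)$. By the classification of surfaces, $\Mod$ acts transitively on the pairs of pants of each type.

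We need the generators of Lickorish and Humphries, in the version with marked points \cite[\S4.4]{FM}, \cite{LP}. Draw $\Sigma$ with its $g$ holes in a row, and put the marked points on the first handle. Let $\mu_0$ consist of a meridian of each handle, a curve joining each pair of consecutive holes, and parallel copies of the first meridian on both sides of each marked point; isotopic repetitions are discarded. Then $\Mod$ is generated by the twists about the curves of $\mu_0$ and about the $g$ curves surrounding the holes. We retain only the following.

\begin{pro}\label{pro:gens}
There is a multicurve $\mu_0$ whose pieces include a pair of pants of each type that occurs, and such that $\Mod$ is generated by Dehn twists about curves meeting each curve of $\mu_0$ at most once.\qed
\end{pro}

\subsection{The one-dimensional strata}
The next statement is well known. We recall how it follows from \cite{AC2}.

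\begin{lem}\label{lem:F}
A class in $H^2(\Mbar,\QQ)$ is zero if it has degree zero on the closure of every one-dimensional stratum of the stratification by dual graphs.
\end{lem}
\begin{proof}
We use induction on the dimension, allowing $g=0$. The claim is clear in dimension at most one. For $\Mbar_{0,5}$ and $\Mbar_{1,2}$ it follows from Poincar\'e duality, because the boundary curves span $H^2$. In dimension at least three, $H^2(\Mbar,\QQ)$ injects into the sum of the groups $H^2$ of the sources of the gluing morphisms onto the boundary divisors \cite[Lem.~2.6]{AC2}. Each source is a stack of stable curves or a product of two such stacks. These stacks have $H^1=0$ \cite[Thm.~2.1]{AC2}, so the K\"unneth formula and the induction hypothesis finish the proof.
\end{proof}

\section{The degrees of a line bundle at the boundary}\label{sect:degrees}
We proceed in three steps.
\begin{enumerate}
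\item In \S\ref{sect:one} we prove the theorem for $\M_{1,2}$.
\item In \S\ref{sect:piece} we attach a degree to each piece of $\Sigma$, and we translate the first step into a relation between these degrees.
\item In \S\ref{sect:pants} we solve these relations.
\end{enumerate}

\subsection{Curves of genus one}\label{sect:one}
\begin{theor}[Shioda, {\cite[Thm.~5.1]{Sh}}]\label{thm:shioda}
Over any cover of $\M_{1,1}$, every section of the universal elliptic curve is torsion.\qed
\end{theor}

We stress that this holds for all subgroups of finite index of $\mathrm{SL}_2(\ZZ)$, whether or not they are congruence subgroups.

\begin{pro}\label{pro:12}
Every section over a cover of $\M_{1,2}$ has a positive multiple which is an integral combination of the two markings.
\end{pro}
\begin{proof}
Let $E\to Y$ be the universal elliptic curve over the connected modular curve of level $3$. We take the second marking as the origin, so that $\M_{1,2}\times_{\M_{1,1}}Y=E\setminus\{0\}$. After enlarging the cover, we may write it as a connected finite \'etale morphism $\pi\colon B\to E\setminus\{0\}$. After subtracting a multiple of the origin, the section becomes a $Y$-morphism $\nu\colon B\to E$. We must find integers $a\neq0$ and $b$ with $a\nu=b\pi$.

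For $m\ge2$, each component of $\pi^{-1}(E[m]\setminus\{0\})$ is finite and \'etale over $Y$. By Theorem \ref{thm:shioda}, $\nu$ is torsion on it. Thus $\nu(z)$ is a torsion point whenever $\pi(z)$ is.

Let $y\in Y$ be a point such that $E_y$ has no complex multiplication, and let $D$ be a component of $B_y$. The closure of $(\pi,\nu)(D)$ in $E_y\times E_y$ is an irreducible curve containing infinitely many torsion points. By the Manin--Mumford conjecture, proved by Raynaud \cite{Ra}, it is a translate of an elliptic curve by a torsion point. It dominates the first factor, and $\operatorname{End}(E_y)=\ZZ$. Hence $a\nu=b\pi$ holds on $D$ for some integers $a\ne0$ and $b$.

There are uncountably many such points $y$, so one pair $(a,b)$ occurs for infinitely many of them. The closed subset $\{a\nu=b\pi\}$ of the irreducible surface $B$ then contains infinitely many curves. It is therefore all of $B$.
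\end{proof}

\subsection{The degree of a piece}\label{sect:piece}
Let $\overline T=\bigsqcup_\mu T_\mu$ be the augmented Teichm\"uller space of $(\Sigma,x_1,\dots,x_n)$; see \cite{HK}. A point $\tau\in T_\mu$ is a stable curve $C_\tau$ marked by a map from $\Sigma$ which collapses $\mu$ to the nodes. The components of $C_\tau$ correspond to the pieces of $\mu$. The stratum $T_\mu$ is the product of the Teichm\"uller spaces of these pieces, so it is connected. Its closure contains $T_{\mu'}$ whenever $\mu'\supset\mu$.

The point $\tau$ has a neighbourhood $V$ whose quotient by the twists about $\mu$ is a deformation polydisc $U$ of $C_\tau$. The quotient of $V$ by the $l$th powers of these twists is the polydisc $\widetilde U$ of \eqref{eq:chart}. Fix a lifting $T_\emptyset\to\M'$ of $T_\emptyset\to\M$. By Lemma \ref{lem:N}(I), it extends to \'etale morphisms $\widetilde U\to\N$. They are compatible on overlaps, and they cover $\N$ as $\tau$ varies. In this way each $C_\tau$ is identified with a fibre of $\Ccal$, and every fibre is obtained.

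\begin{defn}
Let $L\in\Pic_\QQ(\Ccal)$ and let $S$ be a piece. We denote by $d_L(S)$ the degree of $L$ on the component of $C_\tau$ corresponding to $S$, for $\tau\in T_{\partial S}$.
\end{defn}

In a chart $\widetilde U$, consider the locus where the nodes of $\partial S$ persist. Normalizing along these nodes splits off a flat family of curves corresponding to $S$, on which the degree of $L$ is constant. It follows that $d_L(S)$ is independent of $\tau$, and that it can be computed on any $T_\mu$ with $\mu\supset\partial S$. In particular $d_L$ is \emph{additive}: if $S$ is cut into pieces $S_j$, then $d_L(S)=\sum_j d_L(S_j)$.

\begin{pro}\label{pro:torus}
Let $W$ be a piece of genus one with two ends $p$ and $q$. Cut $W$ into two pairs of pants along two curves which are nonseparating in $W$, and let $P$ be the one containing the end $p$. Then $d_L(P)$ does not depend on the choice of the two curves.
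\end{pro}
\begin{proof}
Fix points in the Teichm\"uller spaces of the other pieces of $\partial W$. They define a gluing morphism $\Mbar_{1,2}\to\Mbar$. The augmented Teichm\"uller space of $W$ is connected, so it maps to a single component $\Bbar$ as in Lemma \ref{lem:N}(III). Let $\Ecal\to\Bbar$ be the stable curve of genus one, with markings $p$ and $q$. It is normal, and we pull $L$ back to it.

By Proposition \ref{pro:12} and Remark \ref{rem:gerbe}, there are $\alpha,\beta\in\QQ$ such that a positive multiple $L'$ of $L-\alpha p-\beta q$ is a line bundle, trivial on all fibres over $\B$. Over $\B$ it is a pullback from the base. Since $\Bbar$ is smooth, $L'$ differs from a pullback from $\Bbar$ by a divisor supported over $\Bbar\setminus\B$.

Remove from $\Bbar$ the locus of curves with a separating node. Each remaining boundary divisor has an integral generic fibre, so its inverse image in $\Ecal$ is a prime divisor. Hence $L'$ is a pullback over this whole open substack, and it has degree zero on every component of every fibre there.

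Pinching the two given curves produces such a fibre. It consists of two rational curves meeting twice, one carrying $p$ and the other $q$. Thus $d_L(P)=\alpha$.
\end{proof}

\subsection{Pairs of pants}\label{sect:pants}
In this subsection we assume $(g,n)\ne(1,1)$. The next proof checks a connectivity statement on generators of $\Mod$, in the manner of Putman \cite{Pu}.

\begin{lem}\label{lem:type}
Two pairs of pants of the same type have the same degree $d_L$.
\end{lem}
\begin{proof}
Let $P$ be a piece of $\mu_0$ of the given type, and let $t_c$ be one of the generating twists of Proposition \ref{pro:gens}. By transitivity and induction on word length, it suffices to prove
\begin{equation}\label{eq:twist}
d_L(\varphi\, t_c^{\pm1}P)=d_L(\varphi P)\qquad\text{for all }\varphi\in\Mod.
\end{equation}
If $c$ crosses no cuff of $P$, then $t_cP=P$. Otherwise, $c$ crosses the boundary of $P$ an even number of times, and crosses each cuff at most once. So it meets $P$ in a single arc, joining two distinct cuffs $\gamma$ and $\gamma'$.

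A regular neighbourhood of $P\cup c$ has genus one and two ends. One is the third end $p$ of $P$. The other is a new boundary curve $\delta$. This curve does not bound an unmarked disc, for otherwise $\gamma$ and $\gamma'$ would be isotopic. If it bounds a disc with one marked point, we add this disc to the neighbourhood. If it is isotopic to the third cuff of $P$, we replace it by the other side of that cuff.

In all cases we obtain a piece $W$ of genus one with two ends, containing $P$ and $c$. The curves $\gamma$ and $\gamma'$ are nonseparating in $W$, because each meets $c$ once. The twist $t_c$ preserves $W$ and its ends. So \eqref{eq:twist} is Proposition \ref{pro:torus} applied to $\varphi W$.
\end{proof}

\begin{theor}\label{thm:degrees}
For every $L\in\Pic_\QQ(\Ccal)$ there are rational numbers $\kappa,\alpha_1,\dots,\alpha_n$ and a $\QQ$-divisor $Z$ supported over $\N\setminus\M'$ such that
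$$L-\kappa\,\omega-\textstyle\sum_i\alpha_i\sigma_i-Z$$
has degree zero on every irreducible component of every fibre of $\Ccal\to\N$.
\end{theor}
\begin{proof}
\emph{Step 1. The pairs of pants which have a type.}
Let $\kappa$ be the value of $d_L$ on type $0$, with $\kappa=0$ if $g=1$. Let $\alpha_i$ be its value on type $i$. The degree of $\omega$ is $1$ on type $0$ and vanishes on the other types. The degree of $\sigma_i$ is $1$ on type $i$ and vanishes on the other types. After subtracting $\kappa\omega+\sum_i\alpha_i\sigma_i$, we may therefore assume that $d_L$ vanishes on all types.

The surface $\Sigma$ can be cut into a cyclic chain made of $n$ once-marked annuli and $g-1$ tori with two holes. Cut each torus into two pairs of pants along two nonseparating curves. All the resulting pairs of pants have a type, so $d_L(\Sigma)=0$.

In the same way, let $S$ be a piece with exactly two cuffs, which together separate it from a connected complement. Then $S$ can be cut into a linear chain of once-marked annuli and tori with two holes, and so
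\begin{equation}\label{eq:chain}
d_L(S)=0.
\end{equation}

\emph{Step 2. The separating nodes.}
Let $\Delta$ be an irreducible boundary divisor of $\N$ whose general curve has a separating node. The degrees of $L$ on the two components of this curve add up to zero. If the inverse image of $\Delta$ in $\Ccal$ is irreducible, monodromy exchanges the two components. Their degrees are then equal, hence zero.

Otherwise let $Z_\Delta$ be one of the two components of the inverse image. It is $\QQ$-Cartier by Lemma \ref{lem:N}(II). Its degrees on the two components of the general fibre over $\Delta$ are $-1/l$ and $1/l$, and it is trivial away from $\Delta$. We subtract from $L$ the multiple of $Z_\Delta$ which makes both degrees zero.

Having done this for every $\Delta$, we have
\begin{equation}\label{eq:side}
d_L(S)=0\quad\text{whenever $S$ is one side of a separating curve.}
\end{equation}
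The conclusions of Step 1 still hold, because the degrees in question are computed on curves without separating nodes.

\emph{Step 3. The remaining pairs of pants.}
By additivity it is enough to show $d_L(P)=0$ for every pair of pants $P$. The number of ends of $P$ which lie on nonseparating cuffs is $0$, $2$ or $3$.

If it is $0$, the complement of $P$ is a union of sides of separating curves. We conclude by \eqref{eq:side} and $d_L(\Sigma)=0$.

If it is $3$, the cuffs are distinct. Each component of the complement is attached along at least two of them, so the complement is connected. Thus $P$ has type $0$.

Suppose that it is $2$. If the two ends lie on the same cuff, then $P$ is obtained by cutting a torus with one hole, and \eqref{eq:side} applies. If they lie on distinct cuffs, the third end is a marked point or lies on a separating curve. In the first case $P$ has a type. In the second case, let $S'$ be the side of the separating curve which does not contain $P$. Then \eqref{eq:chain} applies to the union of $P$ and $S'$, and \eqref{eq:side} applies to $S'$. Hence $d_L(P)=0$.
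\end{proof}

\section{The sections over an arbitrary cover}\label{sect:main}
\subsection{Line bundles of multidegree zero}
\begin{pro}\label{pro:zero}
Let $L$ be a line bundle on $\Ccal$ which has degree zero on every irreducible component of every fibre. Then $L$ induces a torsion section over $\M'$.
\end{pro}
\begin{proof}
Let $f\colon X\to\N$ be a morphism from a smooth connected projective curve. Set
$$q(f)=-(L\cdot L),$$
where the intersection number is computed on the surface $\Ccal_X$. This is the degree of $f^*D$, where $D$ is the inverse of the Deligne pairing $\langle L,L\rangle\in\Pic(\N)$.

\emph{Step 1. Curves meeting $\M'$.}
Suppose that $f(X)$ meets $\M'$. Let $S$ be a resolution of $\Ccal_X$ and let $F$ be a smooth fibre. We have $L\cdot F=F\cdot F=0$. By the Hodge index theorem, $q(f)\ge0$, and equality holds only if $L$ is numerically equivalent to $cF$ for some $c\in\QQ$. In that case a positive multiple of $L-cF$ lies in $\Pic^0(S)$.

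Suppose moreover that the monodromy on $H^1(F,\QQ)$ has no nonzero invariant vector. Then $H^1(S,\QQ)\to H^1(F,\QQ)$ is zero, and so is $\Pic^0(S)\to\Pic^0(F)$. Under this hypothesis, $q(f)=0$ implies that $L$ is torsion on every smooth fibre over $X$.

\emph{Step 2. Curves over the one-dimensional strata.}
Suppose that $X$ maps onto the closure of a one-dimensional stratum of $\Mbar$. We claim that $q(f)=0$.

After a finite base change, $\Ccal_X$ is glued from constant three-pointed lines and one family pulled back from $\Mbar_{0,4}$ or $\Mbar_{1,1}$. The number $L\cdot L$ is the sum of the contributions of these families. On a family of genus zero, a line bundle of multidegree zero is a pullback from the base, so it contributes zero.

For the family of genus one, $f$ lifts to a stack $\Bbar$ as in Lemma \ref{lem:N}(III), with $k=1$. By Theorem \ref{thm:shioda} and Remark \ref{rem:gerbe}, a power of $L$ is trivial on the generic fibre. All fibres of this family are integral, so this power is a pullback from $X$. Its contribution is again zero.

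\emph{Step 3. The norm.}
The line bundle $\sum_{\gamma\in G}\gamma^*D$ descends along the $G$-torsor $\N\to\M(l)$. By \eqref{eq:chart}, its $l$th power descends further to a line bundle $D_0$ on $\Mbar$. Step 2, applied to all the morphisms $\gamma\circ f$, shows that $D_0$ has degree zero on the one-dimensional strata. By Lemma \ref{lem:F}, it has degree zero on every curve. Therefore
$$\textstyle\sum_{\gamma\in G}q(\gamma\circ f)=0$$
for every $f$. If $f(X)$ meets $\M'$, all the terms are nonnegative by Step 1. Hence $q(f)=0$.

\emph{Step 4. Conclusion.}
Let $X^\circ$ be a general linear curve section of the smooth quasi-projective variety $\M'$. By the Lefschetz theorem for quasi-projective varieties \cite{GM}, it is connected and $\pi_1(X^\circ)\to\pi_1(\M')$ is surjective. Since $\N$ is proper, a finite cover of $X^\circ$ extends to a morphism $f\colon X\to\N$ from a projective curve. Its monodromy group has finite index in $\mathrm{Sp}_{2g}(\ZZ)$, so it fixes no nonzero vector.

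By Steps 1 and 3, the section $\nu$ induced by $L$ is torsion at every point of $X^\circ$. The curves $X^\circ$ cover a dense open subset of $\M'$. This open set is thus contained in the countable union of the closed subsets $\{m\nu=0\}$, $m\ge1$. One of them is all of $\M'$.
\end{proof}

\subsection{The main theorem}
\begin{theor}\label{thm:main}
Let $\M'$ be a cover of $\M_{g,n}$ and let $\nu$ be a rational section of the relative Picard scheme over $\M'$. There are integers $r\ge1$, $k$, $h_1,\dots,h_n$ such that
$$r\nu=\big[\omega^{\otimes k}(h_1\sigma_1+\dots+h_n\sigma_n)\big].$$
\end{theor}
\begin{proof}
For $(g,n)=(1,1)$ this is Theorem \ref{thm:shioda}. Otherwise, enlarge $\M'$ so that \S\ref{sect:twisted} applies. By Lemma \ref{lem:N}(II), a positive multiple of $\nu$ is induced by a line bundle $L$ on $\Ccal$. By Theorem \ref{thm:degrees}, a positive multiple of $L-\kappa\omega-\sum_i\alpha_i\sigma_i-Z$ is a line bundle of multidegree zero. By Proposition \ref{pro:zero}, it induces a torsion section. Since $Z$ does not meet the fibres over $\M'$, clearing denominators gives the statement.
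\end{proof}

\begin{cor}\label{cor:multi}
Let $\mathsf Y$ be an integral closed substack of the universal Picard scheme over $\M_{g,n}$. The following conditions are equivalent.
\begin{enumerate}
\item The normalization of $\mathsf Y$ is finite and \'etale over $\M_{g,n}$.
\item The stack $\mathsf Y$ is a connected component of some $\mathsf R(r,k,h)$.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (2) implies (1). Under (1), the normalization is a cover equipped with a section. By Theorem \ref{thm:main}, the section factors through some $\mathsf R(r,k,h)$. A morphism between finite \'etale stacks over $\M_{g,n}$ is open and closed, so its image $\mathsf Y$ is a connected component.
\end{proof}

\subsection{Prym varieties of arbitrary covers}
\begin{cor}\label{cor:prym}
Let $(C,x_1,\dots,x_n)$ be a very general point of $\M_{g,n}$. For every finite morphism $C'\to C$ of smooth connected curves which is \'etale away from the $x_i$, the space
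$$\Hom\big(J(C'),J(C)\big)\otimes\QQ$$
is spanned by the norm. In particular, $J(C)$ is not an isogeny factor of the Prym variety of $C'\to C$.
\end{cor}
\begin{proof}
The kernel of $\Mod_{g,n+1}\to\Mod_{g,n}$ is $\Pi=\pi_1(C\setminus\{x_1,\dots,x_n\})$. The profinite completion of $\Pi$ has trivial centre, so it injects into that of $\Mod_{g,n+1}$; see \cite{An}. Hence every subgroup of finite index of $\Pi$ contains $\Pi\cap\Gamma$ for some normal subgroup $\Gamma\subset\Mod_{g,n+1}$ of finite index. We may take $\Gamma$ inside the subgroup of level $3$.

The statement for a cover implies the statement for every cover that it dominates. So it suffices to treat the covers defined by these subgroups $\Pi\cap\Gamma$. There are countably many, and we may fix one.

Let $\M'\to\M_{g,n+1}$ correspond to $\Gamma$, and let $\M''\to\M_{g,n}$ correspond to its image. The morphism $\M'\to\M''$ is a locally trivial family of covers of the punctured curves. Filling in the punctures gives a smooth proper family of covers $\pi\colon C'\to C$. The scheme of homomorphisms between the two relative Jacobians is a countable disjoint union of finite unramified $\M''$-schemes. Since $\M''$ is smooth, its dominant components are \'etale. Thus, at a very general point, every homomorphism $u\colon J(C')\to J(C)$ extends over a finite \'etale cover of $\M''$.

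Pull $\M'$ back to this cover. We obtain a cover of $\M_{g,n+1}$, whose points are the points $y\in C'$ not lying over the $x_i$; the last marking is $\pi(y)$. Let $e>0$ be the degree of $A=\pi^*\omega_C(\sum_i x_i)$. Then
$$\nu(y)=u\big(e\,[y]-A\big)$$
is a section over this cover. By Theorem \ref{thm:main}, there are integers $r\ge1$ and $h$ such that $r\nu(y)-h[\pi(y)]$ is independent of $y\in C'$. Subtracting the values at two points, we find that $re\cdot u$ and $h$ times the norm agree on all classes $[y]-[y']$. These classes generate $J(C')$, so the two homomorphisms are equal.
\end{proof}

\end{document}
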